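\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\hit}{\operatorname{hit}}
\newcommand{\sep}{\operatorname{sep}}

\begin{document}
\title{The Cut Condition is Enough, up to a Constant,\\ in Planar Networks with Vertex Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a multiflow problem in which the capacities are on the vertices of the
supply graph. For the demands to be routable, every set of vertices must have
capacity at least the total demand that it separates. We prove that in planar
graphs this condition is sufficient up to an absolute constant factor, for
arbitrary demands. The best previous bound was $O(\sqrt{\log n})$. A constant
was known when all terminals lie on one face, but to our knowledge not even for
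series-parallel graphs with arbitrary demands.

The theorem contains its counterpart for edge capacities, the recently proved
planar embedding conjecture, and we obtain it by a reduction to that case. The
main step shows that, after identifications that change large distances by only
a constant factor, the edges at every vertex can be enclosed by a bounded number
of short cycles.
\end{abstract}

\section{Introduction}

If a network cannot carry a set of demands, must there be a bottleneck that
explains the failure? For one commodity the answer is yes, whether the limits
are placed on the links or on the nodes. For several commodities it is no, and
one can ask either for the networks in which cuts tell the exact truth, or for
those in which they tell it up to a constant factor.

With capacities on edges, both questions are well advanced. Chakrabarti,
Fleischer and Weibel~\cite{CFW} answered the first for series-parallel networks
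and pointed to planar networks as the next case. The second was answered for
series-parallel networks in~\cite{GNRS}, and very recently for all planar
networks~\cite{OAI}.

Much less is known when the capacities are on vertices. This model is more
general, and exact theorems fail in it even when all terminals lie on one
face~\cite{LMM}. The usual route to approximate theorems, through embeddings
into $L_1$, does not apply directly either. In this paper we settle the
approximate question for all planar networks with vertex capacities.

\subsection{Basic Definitions and Background}

An instance $(G,H,c,D)$ consists of an undirected \emph{supply graph}
$G=(V,E)$, a \emph{demand graph} $H$ on $V$, capacities $c_v\ge0$ on the
vertices, and demands $D_{st}\ge0$ on the edges of $H$. It is \emph{routable
with congestion $\alpha$} if we can assign nonnegative values to the paths of
$G$ so that the $s$--$t$ paths have total value $D_{st}$ for each demand, and the
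paths containing $v$ have total value at most $\alpha c_v$ for each vertex.

A set $S$ of vertices, or of edges, \emph{separates} $s$ and $t$ if every
$s$--$t$ path contains an element of $S$. In particular, a vertex set containing
$s$ separates $s$ from every $t$. The \emph{vertex cut condition} is
\[
 \sum_{st:\ S\text{ separates }s,t}D_{st}\ \le\ \sum_{v\in S}c_v
 \qquad\text{for all }S\subseteq V.
\]
It is necessary for routing with congestion $1$. The \emph{vertex flow-cut gap}
of $G$ is the least congestion that suffices for all instances on $G$ that
satisfy it.

Edge capacities are a special case: subdivide each edge by a vertex having the
capacity of that edge, and give the old vertices very large capacities. This
preserves planarity. For edge capacities, the flow-cut gap of $G$ equals the
worst distortion of its shortest-path metrics into $L_1$~\cite{LLR,GNRS}. The
planar case is the following theorem.

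\begin{theorem}[{\cite[Theorem 1.1]{OAI}}]\label{thm:l1}
There is a constant $\gamma\ge1$ such that every finite connected planar graph
with positive edge lengths and shortest-path metric $d$ has a map $f$ from its
vertices into $L_1$ with
$d(x,y)\le\|f(x)-f(y)\|_1\le\gamma\,d(x,y)$ for all $x,y$.
\end{theorem}

\subsection{Our Contributions}

\begin{theorem}[Vertex Routing Theorem]\label{thm:main}
There is an absolute constant $\alpha$ such that every instance with a planar
supply graph that satisfies the vertex cut condition is routable with
congestion $\alpha$.
\end{theorem}

There is no restriction on the demand graph, the degrees or the capacities. It
follows, for example, that the multiflow linear program determines the value of
the non-uniform sparsest vertex cut of a planar graph within a constant factor.

We prove the dual statement. Given weights $w:V\to(0,\infty)$, let $d_w(s,t)$ be
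the least total weight of the vertices of an $s$--$t$ path, its ends included.

\begin{theorem}[Random Separator Theorem]\label{thm:measure}
There is an absolute constant $K$ such that, for every connected planar graph
with positive vertex weights $w$, some measure $\nu$ on the subsets of $V$
satisfies
\[
 \nu\{S: v\in S\}\le K\gamma\,w(v),\qquad
 \nu\{S: S\text{ separates }s,t\}\ge d_w(s,t)
\]
for all vertices $v$ and all $s\ne t$.
\end{theorem}

Theorem~\ref{thm:l1}, which comes from a 2026 preprint, is the only substantial
outside result that we use. We use only its statement. Independently of that
preprint, our proof shows that the worst vertex flow-cut gap of planar graphs is
at most a constant times their worst edge flow-cut gap.

An $L_1$ embedding gives a measure on cuts that charges each \emph{edge} in
proportion to its length. A vertex has to be deleted whenever any of its edges
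is cut, so its charge may be too large by a factor equal to its degree. We
remove this factor in two steps. Section~\ref{sec:enclosed} shows that the edges
at a vertex can be charged together if they lie inside a cycle whose length is
comparable to the weight of the vertex. Section~\ref{sec:main} creates such
cycles where none exist, by identifying the far ends of many edges. These
identifications occur at all scales, and the main task is to show that their
effects on distances do not accumulate.

\subsection{Other Related Work}

Feige, Hajiaghayi and Lee~\cite{FHL} showed how to round vertex-capacitated flow
programs using embeddings into the line. This gives a gap of $O(\log n)$ in
general graphs, and a constant gap for uniform demands in planar graphs. With
Rao's embedding~\cite{Rao} it gives $O(\sqrt{\log n})$ for arbitrary demands in
planar graphs. The same method applies to polymatroidal networks~\cite{CKRV}. It
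cannot give a constant even for series-parallel graphs, because of the lower
bound of Newman and Rabinovich~\cite{NR}.

The closest earlier result is due to Lee, Mendel and Moharrami~\cite{LMM}, who
proved Theorem~\ref{thm:main} when all terminals lie on one face. Krauthgamer,
Lee and Rika~\cite{KLR} obtained a bound logarithmic in the number of faces
that cover the terminals. For edge capacities, Kumar~\cite{Kumar} proved a
constant gap when the two ends of each demand share a face, and
\cite{OAItw} gives a constant gap for bounded treewidth.

We borrow several standard tools. Heights in a shortest-path tree, with each
non-tree edge split at its highest point, are also the starting point
of~\cite{OAI}. Cutting at randomly shifted distances follows~\cite{KPR,Rao}.
Lemma~\ref{lem:compress} is a version for separators of the Poisson construction
that truncates $L_1$ metrics; see~\cite{MN}.

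\section{Definitions and Preliminaries}

We regard an edge as an interval, so a \emph{point} of a graph may be interior
to an edge. Our plane graphs have a \emph{root} $o$. The \emph{height} $h(x)$ of
a point is its distance from $o$, and a \emph{root path} of $x$ is a shortest
path from $x$ to $o$. The \emph{inside} of a cycle avoiding $o$ is its open side
that does not contain $o$.

\subsection{Measures on Separators}

For a finite measure $\nu$ on sets of edges, or on sets of vertices, write
\[
 \hit_\nu(F)=\nu\{S:S\cap F\neq\emptyset\},\qquad
 \sep_\nu(s,t)=\nu\{S:S\text{ separates }s,t\}.
\]
Both quantities are linear in $\nu$. When we construct a measure at random, it
is therefore enough to bound them in expectation.

\begin{lemma}\label{lem:compress}
For every $\nu$ and $T>0$ there is a measure $\nu^{[T]}$ of total mass $T$ such
that
\[
 \hit_{\nu^{[T]}}(F)\le\hit_\nu(F),\qquad
 \sep_{\nu^{[T]}}(s,t)\ge\tfrac12\min\{T,\sep_\nu(s,t)\}
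\]
for all $F,s,t$.
\end{lemma}
\begin{proof}
Sample sets by a Poisson process of intensity $\nu/T$, and let $\nu^{[T]}$ be
$T$ times the law of their union. A family of measure $x$ is sampled at least
once with probability $1-e^{-x/T}$, and
$\frac12\min\{T,x\}\le T(1-e^{-x/T})\le x$.
\end{proof}

A \emph{bond} is an edge cut whose two sides are connected.

\begin{lemma}\label{lem:bonds}
A connected planar graph with nonnegative edge lengths $\ell$ and distance $d$
has a measure $\mu$ on its bonds with $\hit_\mu(\{e\})\le\ell(e)$ for all edges
and $\sep_\mu(s,t)\ge d(s,t)/\gamma$ for all vertices.
\end{lemma}
\begin{proof}
Contract the edges of length zero, apply Theorem~\ref{thm:l1}, divide by
$\gamma$, and write the resulting metric as a nonnegative combination of cuts.
Each cut is a disjoint union of bonds. If $s$ and $t$ are on opposite sides of
the cut, one of these bonds separates them, by parity along an $s$--$t$ path.
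\end{proof}

\subsection{Properties of Shortest-Path Trees}\label{sec:trees}

Consider a connected plane graph with positive edge lengths, in which $o$ has
degree one and every vertex has a unique root path. These paths form a tree.
Every other edge has an interior point with two root paths, called its
\emph{tip}. A tip $\tau$ determines a fundamental cycle $\Gamma_\tau$. The set
$\Delta_\tau$ of points inside $\Gamma_\tau$ is its \emph{disc}.

The \emph{cone} $T_v$ of a vertex $v\neq o$ is the set of points other than $v$
all of whose root paths pass through $v$. A tip is an \emph{exit} of $v$ if
exactly one of its root paths passes through $v$. Discs and cones are open
subsets of the graph. The boundary of $\Delta_\tau$ is contained in
$\Gamma_\tau$, and the boundary of $T_v$ consists of $v$ and its exits. If
$\tau$ is an exit of $v$, then $v\in\Gamma_\tau$.

\begin{lemma}\label{lem:laminar}\leavevmode\\
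$\langle a\rangle$ Two discs are nested or disjoint. If $\Delta_\sigma$ meets
$\Gamma_\tau$, then $\Delta_\tau\cup\{\tau\}\subseteq\Delta_\sigma$.\\
$\langle b\rangle$ Two cones are nested or disjoint. If $u\in T_v$, then
$T_u\subseteq T_v$.\\
$\langle c\rangle$ If $v\in\Delta_\tau$, then $T_v\subseteq\Delta_\tau$. If
$v\notin\Delta_\tau$ and $\tau$ is not an exit of $v$, then $\Delta_\tau$ is
contained in $T_v$ or disjoint from it.
\end{lemma}
\begin{proof}
The non-tree edges form a spanning tree of the dual graph. Root it at the face
incident with $o$. The faces inside $\Gamma_\tau$ are those below the edge of
$\tau$, which gives $\langle a\rangle$. Part $\langle b\rangle$ follows from the
definition.

For $\langle c\rangle$, note that root paths of points of $\Gamma_\tau$ avoid
$\Delta_\tau$. Hence no root path enters $\Delta_\tau$ from outside, which
proves the first assertion. Now suppose $v\notin\Delta_\tau$ and
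$x\in\Delta_\tau\cap T_v$. A root path of $x$ reaches $\Gamma_\tau$ no later
than it reaches $v$, so $v$ is on a root path of $\tau$. If $\tau$ is not an
exit, then $v$ is on both. Every root path from $\Delta_\tau$ joins one of these
two, so $\Delta_\tau\subseteq T_v$.
\end{proof}

\section{From Separators to Multiflows via LP Duality}

We deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:measure}. By the cut
condition for $S=\emptyset$, we may treat each component of $G$ separately. By
linear programming duality, the instance is routable with congestion $\alpha$ if
and only if
\[
 \sum_{st}D_{st}\,d_w(s,t)\le\alpha\sum_v c_v\,w(v)
\]
for all nonnegative $w$. By continuity it suffices to consider positive $w$.
With $\nu$ from Theorem~\ref{thm:measure}, the vertex cut condition gives
\[
 \sum_{st}D_{st}\,d_w(s,t)
 \le\int\sum_{st:\ S\text{ separates }s,t}D_{st}\;d\nu(S)
 \le\int\sum_{v\in S}c_v\;d\nu(S)
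 \le K\gamma\sum_vc_v\,w(v).
\]
Thus $\alpha=K\gamma$ suffices.

\section{Edges Enclosed by a Short Cycle}\label{sec:enclosed}

In this section $Y$ is a connected plane graph with a root $o$, nonnegative edge
lengths $\ell$, and distance $d$. A set $F$ of edges at a vertex $u$ is
\emph{$L$-enclosed} if each has length at most $L$, and they all lie on or inside
a cycle of length at most $L$ that contains $u$ and avoids $o$.

\begin{lemma}\label{lem:enclosed}
Let $F_1,\dots,F_k$ be edge sets of $Y$, where $F_j$ is $L_j$-enclosed and
$L_j>0$. There is a measure $\nu$ on sets of edges such that, for all edges $e$,
indices $j$ and vertices $s,t$,
\[
 \hit_\nu(\{e\})\le2\ell(e),\qquad \hit_\nu(F_j)\le40L_j,\qquad
 \sep_\nu(s,t)\ge\frac{d(s,t)}{4000\gamma}.
\]
\end{lemma}

The rest of this section proves the lemma. We first pinch the deep, narrow parts
of $Y$. After that, a bond that meets $F_j$ either cuts its cycle or is confined
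to a small range of heights.

\subsection{Pinching pockets}

For each $j$ take the power of two in $[4L_j,8L_j)$, and call these numbers the
\emph{scales}. For each scale $\delta$ choose $\theta_\delta\in[0,\delta)$
uniformly and independently. The \emph{$\delta$-levels} are the numbers
$\eta\in\theta_\delta+\delta\mathbb Z$ with $\eta>\delta$. Almost surely, levels
of different scales are distinct, and no level is the height of a vertex or of a
local maximum of $h$.

Let $\eta$ be a $\delta$-level, let $P$ be a component of $\{h>\eta\}$, and let
$P^-$ be the component of $\{h>\eta-\delta\}$ containing it. Call $P$ a
\emph{pocket of scale $\delta$} if $\partial P^-$ has diameter at most
$3\delta$. For each pocket $P$, subdivide $Y$ at the points of $\partial P$ and
identify these points to one vertex. Let $Y'$ be the resulting graph and $d'$
its distance. Only points of equal height are identified, so $h$ is still the
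distance from $o$.

The graph $Y'$ is planar. Indeed, pockets are nested or disjoint, each is
connected, and each has a connected complement, because root paths do not enter
it from outside. Thus $Y'$ is glued together, at the new cut vertices, from
graphs obtained from $Y$ by contracting connected subgraphs.

\begin{claim}\label{clm:pinch}
For vertices $s,t$ of $Y$, we have $d'(s,t)\ge d(s,t)/160$ with probability at
least $1/2$.
\end{claim}
\begin{proof}
Let $r=d(s,t)>0$ and $\lambda=r/160$. The probability that a level of some scale
$\delta\ge r/20$ is within $\lambda$ of $h(s)$ is at most
$\sum2\lambda/\delta\le1/2$. Assume that there is no such level, and that
$d'(s,t)\le\lambda$. Then $Y$ has an $s$--$t$ walk of length at most $\lambda$
that may also jump, at no cost, within sets $\partial P$. All pockets that it
uses have scale less than $r/20$.

Let $x$ be a lowest point of the walk. Suppose $x\in P^-$ for a used pocket $P$
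of scale $\delta$. Then the whole walk lies in $P^-$, since the ends of each jump
are joined in $Y$ without going below their height. So $s$ and $t$ are within
$\delta+\lambda$ of $\partial P^-$. This gives $r\le5\delta+2\lambda<r$, a
contradiction.

Hence $x$ is in no such $P^-$. Consider either half of the walk, directed away
from $x$. Suppose its last jump ends at $y\in\partial P$, where $P$ has scale
$\delta$. It visits a point $z\in\partial P^-$ earlier. The portion from $z$ to
$y$ has length at least $\delta$, whereas $d(z,y)\le4\delta$. Repeat the argument
on the portion from $x$ to $z$. It follows that the ends of each half are at
distance at most four times its length. So $r\le4\lambda$, again a
contradiction.
\end{proof}

The \emph{span} of a bond of $Y'$ is the difference between the largest and
smallest heights of ends of its edges.

\begin{claim}\label{clm:span}
Let $F=F_j$ and $L=L_j$, and let $C$ be the enclosing cycle. A bond of $Y'$ that
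contains a piece of an edge of $F$, but no piece of $C$, has span less than
$18L$.
\end{claim}
\begin{proof}
If a set $\partial P$ has points on both sides of $C$, then $C$ meets both the
closure and the complement of $P$, so it meets $\partial P$. Thus the image of
$C$ still separates its inside from its outside in $Y'$. One side of the bond
avoids this image. That side is connected and contains an inside vertex, so all
edges of the bond are inside $C$.

Let $u$ be the vertex of $C$ common to the edges of $F$. Heights on $C$ are
within $L/2$ of $h(u)$, and root paths from inside meet $C$. So inside points
have height at least $h(u)-L/2$. Take the scale $\delta\in[4L,8L)$ and the
$\delta$-level $\eta$ with $h(u)+L<\eta-\delta\le h(u)+L+\delta$. Any two inside
points of height $\eta-\delta$ are at distance at most
$2(\delta+3L/2)+L/2\le3\delta$. Hence every component of $\{h>\eta\}$ inside $C$
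is a pocket.

The edges of $F$ avoid these pockets, and a bond cannot have edges on both sides
of a cut vertex. All ends of edges of the bond therefore have height at most
$\eta<h(u)+17L$.
\end{proof}

\subsection{Grouping bonds by span}

Apply Lemma~\ref{lem:bonds} to $Y'$ to obtain $\mu$. A bond of positive measure
contains an edge of positive length on a root path, so its span is positive. For
each power of two $\delta$, let $\mu_\delta$ be the restriction of $\mu$ to bonds
with span in $[\delta,2\delta)$. For real $\eta$, consider the edges of $Y'$ with
exactly one end above height $\eta$. Lebesgue measure on $\eta$ gives a measure
$\kappa$ on these sets. Put
\[
 \nu=\kappa+\sum_\delta\mu_\delta^{[\delta]}.
\]
We regard $\nu$ as a measure on edge sets of $Y$, by replacing each piece of an
edge with the whole edge. Clearly $\hit_\nu(\{e\})\le2\ell(e)$.

For $\hit_\nu(F_j)$, the measure $\kappa$ contributes at most $2L_j$. The terms
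with $\delta\le18L_j$ have total mass at most $36L_j$. By Claim~\ref{clm:span},
the other terms contribute at most the measure of the bonds that cut the
enclosing cycle, which is at most $L_j$.

Finally fix $s,t$, and let $y=\sep_\kappa(s,t)$ in $Y'$. Take a bond that
separates $s$ from $t$, say with $s$ on the side not containing $o$. Let $\eta_0$
be the largest height of an end of one of its edges. Every level in
$[\eta_0,h(s))$ separates $s$ from $t$, so $\eta_0\ge h(s)-y$. If the bond has
span at most $\sigma$, it therefore cuts a fixed root path of $s$ in an edge
lying between heights $h(s)-y-\sigma$ and $h(s)$. Allowing for the symmetric
case, the separating bonds of span at most $\sigma$ have measure at most
$2(y+\sigma)$.

Thus $\sum_{\delta<y}\sep_{\mu_\delta}(s,t)\le6y$, and
$\sep_{\mu_\delta}(s,t)\le6\delta$ for $\delta\ge y$. By
Lemma~\ref{lem:compress},
\[
 \sep_\nu(s,t)\ge y+\frac{\sep_\mu(s,t)-6y}{12}\ge\frac{d'(s,t)}{12\gamma}.
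\]
Averaging over the levels and applying Claim~\ref{clm:pinch} finishes the proof
of Lemma~\ref{lem:enclosed}.\qed

\section{Proof of the Random Separator Theorem}\label{sec:main}

Let $G$ be a connected simple plane graph, and put $\Lambda=10^6$. At the cost of
a factor $\Lambda$ in $K$, we round all weights up to integer powers of
$\Lambda$.

Subdivide each edge of $G$ once, and attach a new leaf $o$ to some vertex. Call
the result $X$. We call the vertices of $G$ \emph{hubs}, the new vertices
\emph{ports}, and the edges of $X$ \emph{spokes}. Each spoke belongs to one hub
$u$. We make it the union of an \emph{inner segment} of length $1000w(u)$,
starting at $u$, and an \emph{outer segment} with length in $[w(u),2w(u)]$,
ending at the port. The point where they meet is the \emph{foot} of the spoke.
The union of the inner segments at $u$ is the \emph{core} of $u$.

Let $\bar X$ be $X$ with each core contracted to its hub, and let $\bar x$ be the
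image of $x$. In this section, \emph{the distance $d$ and the height $h$ are
those of $\bar X$}, also when applied to points of $X$. In contrast, the length
of a path in $X$ includes its inner segments. We choose the outer lengths
generically, so that Section~\ref{sec:trees} applies to $\bar X$. For distinct
hubs, $d(s,t)\ge d_w(s,t)$.

We will often lift simple paths from $\bar X$ to $X$. A path of length $r$ that
starts at a port lifts to a path of length at most $2001r$, ending at any
prescribed preimage of its end. This holds because each visit to a core follows a
full outer segment of the same hub. If the path starts at a hub $u$, the bound is
$2001r+1000w(u)$.

\subsection{Dividing the spokes of a hub}

Fix a hub $u$. List its spokes in cyclic order as $e_0,e_1,\dots,e_n$, where
$e_0$ is on its root path. An exit $\tau$ of $u$ is \emph{low} if
$h(\tau)\le h(u)+100w(u)$. The cycle $\Gamma_\tau$ uses $e_0$ and one other spoke
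of $u$, which \emph{carries} $\tau$. Call $\tau$ a \emph{left} exit if the angle
from $e_0$ to $e_1$ is inside $\Gamma_\tau$, and a \emph{right} exit otherwise.

Let $e_p$ be the last spoke carrying a low left exit, and $e_q$ the first
carrying a low right exit. Set $p=0$ or $q=n+1$ if there is none. The insides of
the cycles of a left and a right exit cannot be nested, so they are disjoint.
Hence $p\le q$.

We define up to three \emph{sites} at $u$. Site $i$ has a hub $u_i=u$, a weight
$w_i=w(u)$, an interval $F_i$ of spokes, an open \emph{region}
$U_i\subseteq\bar X$, and a \emph{margin} $m_i$.
\begin{itemize}
\item The two \emph{disc sites} have $F_i=\{e_1,\dots,e_{p-1}\}$ and
$F_i=\{e_{q+1},\dots,e_n\}$. Each has $U_i=\Delta_{\tau_i}$, where $\tau_i$ is,
respectively, a low left exit carried by $e_p$ or a low right exit carried by
$e_q$. Their margin is $m_i=1000w_i$.
\item The \emph{cone site} has $F_i=\{e_{p+1},\dots,e_{q-1}\}$, region
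$U_i=T_u$, and margin $m_i=40w_i$.
\end{itemize}
We discard sites with $F_i=\emptyset$. At most three spokes of $u$ belong to no
site. A spoke of one site does not enter the disc of another site at the same
hub. The ports of $F_i$ lie in $U_i$; for a cone site this is because no spoke of
$F_i$ carries a low exit.

Every $z\in\partial U_i$ satisfies
\begin{align}
 &d(z,u_i)=h(z)-h(u_i) &&\text{for a cone site},\label{eq:cone}\\
 &h(z)\le h(u_i)+100w_i,\quad d(z,u_i)\le h(u_i)-h(z)+200w_i
 &&\text{for a disc site}.\label{eq:disc}
\end{align}
In fact \eqref{eq:disc} holds for all $z\in\Gamma_{\tau_i}$, with a path inside
that cycle's edge set: go up to $\tau_i$ and then down to $u_i$.

The \emph{territory} $R_i\subseteq X$ is the preimage of $U_i$, together with the
inner segments of those spokes of $u_i$ that enter $U_i$, but without the point
$u_i$.

\subsection{Creating short cycles}\label{sec:zones}

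Number the sites $1,\dots,N$ by nondecreasing margin. Then weights are
nondecreasing, and at equal weight cone sites come first. We process the sites in
this order. Site $i$ receives a \emph{zone} $Z_i\subseteq X$ and some new edges,
called \emph{chords}.

Let $X_i$ be $X$ together with the chords of the sites before $i$. The
\emph{reduced length} of a spoke in $X_i$ is the length of its part outside
$Z_1\cup\dots\cup Z_{i-1}$. Chords have reduced length zero.

A spoke $e\in F_i$ is \emph{near} if $X_i$ has a cycle of reduced length at most
$10^7w_i$ that contains $e$ and a spoke of $u_i$ not in $F_i$. Such a cycle has
on its inside either all spokes of $F_i$ before $e$, or all spokes of $F_i$ after
$e$. Take the last near spoke with a cycle of the first kind, and remove it and
all earlier spokes. Symmetrically, take the first near spoke with a cycle of the
second kind, and remove it and all later spokes. The remaining spokes of $F_i$
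form an interval containing no near spoke. We call them, and their ports and
feet, \emph{far}.

Join consecutive far ports by chords, each drawn alongside the two spokes in the
angle between them. The graph remains plane. Choose $\rho_i$ uniformly from
$(0,w_i/3000)$, independently of earlier choices, and set
\[
 Z_i=\{x\in X:\ d(x,p)\le\rho_i\text{ for some far port }p\text{ of }i\}.
\]
The zone together with its chords is connected, or is empty. It avoids the core
of every hub of weight at least $w_i$. Each $x\in Z_i$ is joined to a far port by
a path in $Z_i$ of length at most $w_i$. It is therefore joined to a far foot by
a path of length at most $3w_i$, which we call a \emph{radial}.

Put $Z_{N+1}=X$ and $w_{N+1}=\infty$. For $1\le i\le N+1$, let $Y_i$ be the plane
graph $X_i$ in which chords have length zero and each spoke $e$ has length
\[
 \ell_i(e)=\text{length of }\ e\cap\bigl(Z_i\setminus(Z_1\cup\dots\cup Z_{i-1})\bigr).
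\]

\begin{lemma}\label{lem:cover}
If $w_i>w(u)$, then in $Y_i$ all but at most six spokes of $u$ are covered by at
most nine sets, each of them $10^7w(u)$-enclosed.
\end{lemma}
\begin{proof}
Every site $k$ of $u$ precedes $i$, and $\ell_i$ is at most the reduced length in
$X_k$. The two intervals removed from $F_k$ are enclosed by their cycles. If $k$
has at least two far spokes, they are enclosed by the cycle formed by its chords
and its two extreme far spokes. Otherwise at most one spoke of $F_k$ is left.
\end{proof}

\subsection{Contracting zones preserves large distances}

A \emph{trail} $W$ is a sequence of paths in $X$ in which consecutive paths are
linked by a \emph{jump} between two points of one zone. Each jump is assigned to
the site of that zone, and $W$ \emph{uses} these sites. Its \emph{cost} $|W|$ is
the total length of its paths. By taking shortcuts we may assume that the paths
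are simple and that no site is used twice; such a trail is \emph{simple}.

Call site $i$ \emph{safe} if every trail from $Z_i$ to a point outside $R_i$ that
uses only sites before $i$ has cost at least $m_i$. In particular, the zone of a
safe site projects into its region. We first study trails that use safe sites,
and then show by induction that all sites are safe.

\begin{lemma}\label{lem:split}
Let $W$ be a simple trail that uses at least one site, and only safe sites. Then
some used site $i$ has the following properties.\\
$\langle a\rangle$ No far foot of $i$ lies in the territory of another used
site.\\
$\langle b\rangle$ Let $a\notin R_i$ be an end of $W$, and let $W'$ be the part
of $W$ from $a$ up to the jump of $i$. Then one of the following holds.
\begin{enumerate}
\item $W'$ splits at a point $z$ into $W_1$ and $W_2$, where
$\bar z\in\partial U_i$ and $|W_2|\ge m_i/2$. Either $z=a$, or $z$ is outside
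$R_i$ and outside the territories of all sites used by $W'$.
\item Site $i$ is a cone site, and $W'$ consists of $W_1$, the jump of a disc
site $j$, and $W_2$. The tip $\tau_j$ is an exit of $u_i$, and
$|W_2|\ge10w_i+250w_j$. No far foot of $j$ lies in the territory of another disc
site used by $W'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $i$ so that $U_i$ is maximal under inclusion among the used regions,
taking a cone site if possible.

If $i$ is a cone site, then $u_i$ is in no used region, by
Lemma~\ref{lem:laminar}$\langle b\rangle,\langle c\rangle$. If $i$ is a disc
site, then every used cone is contained in a used disc. By
Lemma~\ref{lem:laminar}$\langle a\rangle$, no used region then meets
$\Gamma_{\tau_i}$, and each is contained in $U_i$ or disjoint from it. In
particular the cone site of $u_i$ is not used. In both cases $u_i$ is in no used
region, and any other used site at $u_i$ is a disc site, whose region the spokes
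of $F_i$ do not enter. This proves $\langle a\rangle$.

We next find the splitting in $\langle b\rangle$. Suppose that $i$ is a cone site
and that $W'$ uses a disc site whose tip is an exit of $u_i$. Among these choose
$j$ with $U_j$ maximal. Suppose $u_j\in U_k$ for a disc site $k$ used by $W'$.
Then $U_j\cup\{\tau_j\}\subseteq U_k$. So $U_k$ meets $U_i$ without being
contained in it, and $\tau_k$ is an exit of $u_i$ by
Lemma~\ref{lem:laminar}$\langle c\rangle$. This contradicts the choice of $j$.
The far feet of $j$ therefore have the property in case~2.

In all other situations, each region used by $W'$ is contained in $U_i$ or
disjoint from it. Being open, these regions avoid $\partial U_i$. So no jump of
$W'$ passes between $U_i$ and its complement, or has an end over $\partial U_i$.
The last point $z'$ of $W'$ that projects outside $U_i$ thus projects into
$\partial U_i$. If $z'$ is not in a core, take $z=z'$. Otherwise $z'$ is a foot,
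and we follow its simple path backwards until we reach the hub or the end $a$.
Take that point as $z$. It is as required in case~1.

It remains to bound $|W_2|$. Let $k$ be the latest among $i$, the sites used by
$W_2$, and in case~2 the site $j$. We show that $|W_2|\ge m_k/2$, which implies
both bounds.

If $k\ne i$, follow $W_2$ from $Z_k$ to $Z_i$ and append a radial. This trail
uses only sites before $k$, and ends outside $R_k$ by $\langle a\rangle$. Hence
$|W_2|\ge m_k-3w_i\ge m_k/2$. If $k=i$ in case~1, the safety of $i$ applies
directly.

If $k=i$ in case~2, the disc site $j$ precedes the cone site $i$, so
$w_j\le w_i/\Lambda$. Extend $W_2$ from $Z_j$ along a radial, then to $u_j$, then
up to $\tau_j$. This adds at most $(3+2000+200100)w_j\le w_i$ to its cost. Since
$\tau_j\notin R_i$, we get $|W_2|\ge m_i-w_i$.
\end{proof}

The next lemma is the central estimate. Its first part loses nothing, and this
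prevents the factor $2$ in the second part from compounding over the scales.

\begin{lemma}\label{lem:trail}
Let $W$ be a trail from $a$ to $b$ that uses only safe sites.\\
$\langle a\rangle$ If $a$ is outside the territories of all used cone sites, and
$b$ is outside those of all used disc sites, then $h(b)-h(a)\le|W|$.\\
$\langle b\rangle$ If $a$ is outside the territories of all used sites, then
$d(a,b)\le2|W|$.\\
$\langle c\rangle$ If all used sites have weight at most $\omega$, then
$d(a,b)\le2|W|+12\omega$.
\end{lemma}
\begin{proof}
We may assume that $W$ is simple. We prove $\langle a\rangle$ and then
$\langle b\rangle$ by induction on the number of jumps. Both are clear if there
is none. Otherwise take $i$ from Lemma~\ref{lem:split}. Whenever we apply its
part $\langle b\rangle$ at one end of $W$, we write $W_3$ for the part of $W$ on
the other side of the jump of $i$. Appending a radial to a part of $W$ adds no
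jump, and the new end is a foot, which has the same image in $\bar X$ as its hub.

\smallskip\noindent$\langle a\rangle$
Suppose that $i$ is a disc site. Apply Lemma~\ref{lem:split} at the end $b$, so
that case~1 holds. Induction on $W_3$ with a radial gives
$h(u_i)-h(a)\le|W_3|+3w_i$. By \eqref{eq:disc}, $h(z)-h(u_i)\le100w_i$. Induction
on $W_1$ gives $h(b)-h(z)\le|W_1|$. Add these and use $|W_2|\ge103w_i$.

Suppose that $i$ is a cone site, and apply Lemma~\ref{lem:split} at the end $a$.
Induction on $W_3$ with a radial gives $h(b)-h(u_i)\le|W_3|+3w_i$. In case~1,
\[
 h(u_i)\le h(z)\le h(a)+|W_1|.
\]
In case~2, we have $u_i\in\Gamma_{\tau_j}$. By \eqref{eq:disc} and induction on
$W_1$ with a radial of $j$,
\[
 h(u_i)\le h(u_j)+100w_j\le h(a)+|W_1|+103w_j.
\]
In both cases $|W_2|$ covers the additive terms.

\smallskip\noindent$\langle b\rangle$
Apply Lemma~\ref{lem:split} at the end $a$. Induction on $W_3$, started from a
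far foot of $i$, gives
\[
 d(u_i,b)\le2|W_3|+6w_i.
\]
In case~1, induction gives $d(a,z)\le2|W_1|$. Both ends of $W_2$, extended by a
radial, are outside all territories that it uses. So $\langle a\rangle$ gives
$|h(z)-h(u_i)|\le|W_2|+3w_i$. For a cone site, \eqref{eq:cone} yields
\[
 d(z,u_i)+6w_i\le|W_2|+9w_i\le2|W_2|.
\]
For a disc site, \eqref{eq:disc} yields the same with $209$ in place of $9$. Now
add the three distances.

In case~2, induction gives $d(a,u_j)\le2|W_1|+3w_j$. Extend $W_2$ by radials at
both ends, and direct it from the foot of $i$ to the foot of $j$. By
Lemma~\ref{lem:split} it satisfies the hypothesis of $\langle a\rangle$. Together
with \eqref{eq:disc} for $j$, this gives
\[
 d(u_j,u_i)\le h(u_j)-h(u_i)+200w_j\le|W_2|+3w_i+203w_j.
\]
Hence $d(a,b)\le2|W_1|+|W_2|+2|W_3|+9w_i+206w_j\le2|W|$.

\smallskip\noindent$\langle c\rangle$
If $W$ has a jump, cut it at the jump of $i$ and extend both parts by radials.
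Apply $\langle b\rangle$ to each part, starting from its foot.
\end{proof}

\begin{lemma}\label{lem:safe}
Every site is safe.
\end{lemma}
\begin{proof}
Let $i$ be the first site that is not safe, and write $u=u_i$ and $w=w_i$. Take a
trail of cost less than $m_i$ that shows this. Earlier zones avoid the core of
$u$, and the inner segments at $u$ have length $1000w\ge m_i$. So the trail
avoids $u$. Extend it within $Z_i$ so that it starts at the port $p$ of a far
spoke $e$. Its cost is now at most $m_i+w$.

Replace each jump by a route through its zone and chords. This gives a walk in
$X_i-u$. Stop it when it first leaves $R_i$. If it leaves along a chord, first
replace that chord by the two spokes beside it. They belong to a hub of weight at
most $w$. That hub is not $u$: a cone site is the first site of its hub, and for
a disc site the far ports of the other sites at $u$ are outside $U_i$.

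We obtain a walk in $X_i-u$ from $p$ to a point $z$ with
$\bar z\in\partial U_i\setminus\{u\}$. Its reduced length is at most
$m_i+2005w$. All earlier sites are safe, so
Lemma~\ref{lem:trail}$\langle c\rangle$ applies to the walk up to the replaced
chord, if there is one. Allowing $2w$ for $e$ and $4w$ for that chord,
\[
 d(u,z)\le2w+2(m_i+w)+12w+4w=2m_i+20w.
\]

If $i$ is a cone site, then $d(u,z)\le100w$, so $z$ is a low exit of $u$. Its
root path through $u$ arrives along a spoke not in $F_i$. If $i$ is a disc site,
then by \eqref{eq:disc} a path along $\Gamma_{\tau_i}$ of length at most $2220w$
joins $\bar z$ to $u$. It too arrives along a spoke not in $F_i$. In either case
the lifted path has length at most $2001\cdot2220w+1000w$.

The spoke $e$, the walk, and this path together contain a cycle through $e$ and a
spoke of $u$ not in $F_i$. Its reduced length is less than $10^7w$. So $e$ is
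near, a contradiction.
\end{proof}

\subsection{Combining the separators}

A zone \emph{splits} a set if it meets the set but does not contain it.

\begin{lemma}\label{lem:pad}
Let $s$ be a hub, $\omega$ a power of $\Lambda$, and
$B=\{x\in X:d(s,x)\le15\omega\}$. The expected number of sites of weight greater
than $\omega$ whose zones split $B$ is at most $1/2$.
\end{lemma}
\begin{proof}
Fix a weight $w>\omega$. Call a site of weight $w$ \emph{close} if it has a far
port within distance $w/2000$ of $s$. Only the zones of close sites can meet $B$.

Suppose two sites $i,j$ of the same kind are close. By Lemma~\ref{lem:laminar}
we may name them so that $u_j\notin U_i$. The far feet of $j$ are then outside
$R_i$, also when $u_i=u_j$. But a far port of $i$ is joined, through a far port
of $j$, to such a foot by a path of length at most $2001w/1000+2w<m_i$. This
contradicts Lemma~\ref{lem:safe}. So in every outcome at most two sites of weight
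$w$ are close.

Whether $i$ is close is determined before $\rho_i$ is chosen. The distance to its
far ports varies by at most $30\omega$ on $B$. So the conditional probability
that $Z_i$ splits $B$ is at most $90000\,\omega/w$. The expectation is therefore
at most $2\cdot90000\sum_{k\ge1}\Lambda^{-k}<1/2$.
\end{proof}

Apply Lemma~\ref{lem:enclosed} to each $Y_i$, with the enclosed sets that
Lemma~\ref{lem:cover} provides for the hubs of weight less than $w_i$. The
resulting measure does not cut chords, since they have length zero. Replace each
set of spokes by the set of their hubs, to obtain a measure $\nu_i$ on subsets of
$V$. If the spokes separate two hubs in $Y_i$, then their hubs separate them in
$G$. Define
\[
 \nu=\nu_{N+1}+\sum_{w}\Bigl(\sum_{i\le N:\ w_i=w}\nu_i\Bigr)^{[w]},
\]
where $w$ ranges over the weights of the sites.

\begin{claim}\label{clm:upper}
There is an absolute constant $K_1$ with
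$\mathbb E\hit_\nu(\{u\})\le K_1w(u)$ for every $u\in V$.
\end{claim}
\begin{proof}
The terms with $w\le w(u)$ have total mass at most $2w(u)$. If $w_i>w(u)$, then
Lemmas~\ref{lem:enclosed} and~\ref{lem:cover} give
$\hit_{\nu_i}(\{u\})\le10^{10}w(u)$. This quantity is zero unless $\ell_i$ is
positive on some spoke of $u$.

Consider the indices $i$ with $w_i>w(u)$ for which $\ell_i$ is positive on a
spoke of $u$. For each of them except the last, $Z_i$ splits the union of the
spokes of $u$. It therefore splits the ball in Lemma~\ref{lem:pad} with $s=u$ and
$\omega=w(u)$. The expected number of these indices is at most $3/2$, and
Lemma~\ref{lem:compress} finishes the proof.
\end{proof}

\begin{claim}\label{clm:lower}
There is an absolute constant $K_2$ with
$\mathbb E\sep_\nu(s,t)\ge d_w(s,t)/(K_2\gamma)$ for all $s\ne t$.
\end{claim}
\begin{proof}
Let $\omega$ be the power of $\Lambda$ with
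$15\omega<d(s,t)\le15\Lambda\omega$, and let $B$ be as in Lemma~\ref{lem:pad}.
With probability at least $1/2$, no zone of weight greater than $\omega$ splits
$B$. Assume this. Let $i\le N+1$ be the first index such that $w_i>\omega$ and
$Z_i$ meets $B$. Then $B\subseteq Z_i$, and every earlier zone meeting $B$ has
weight at most $\omega$.

Suppose $Y_i$ has an $s$--$t$ path of length at most $\omega$. Follow it until it
first reaches a point $x$ with $d(s,x)\ge15\omega$. Replace its chords, and its
portions in earlier zones, by jumps. This gives a trail from $s$ to $x$ of cost
at most $\omega$ that uses only sites of weight at most $\omega$. By
Lemmas~\ref{lem:trail}$\langle c\rangle$ and~\ref{lem:safe}, we have
$d(s,x)\le14\omega$, a contradiction.

So $s$ and $t$ are at distance at least $\omega$ in $Y_i$. By
Lemmas~\ref{lem:enclosed} and~\ref{lem:compress},
$\sep_\nu(s,t)\ge\omega/(8000\gamma)$. Since
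$\omega\ge d_w(s,t)/(15\Lambda)$, the claim follows.
\end{proof}

By Claims~\ref{clm:upper} and~\ref{clm:lower}, the measure
$K_2\gamma\,\mathbb E\nu$ has the required properties. This proves
Theorem~\ref{thm:measure}, and with it Theorem~\ref{thm:main}.\qed

\section{Discussion}

In planar networks, cuts determine the minimum congestion up to a constant
factor, whether the capacities are on edges, on vertices, or on both. We have
made no effort to control the constant, and it is very large.

We do not know whether the same holds for polymatroidal capacities, as it does
when the terminals lie on one face~\cite{LMM}. In the dual of that problem the
spokes at a hub have different lengths. Lemma~\ref{lem:safe} uses the fact that
every passage through a hub costs an amount comparable to its weight, so a new
idea seems necessary. It is also natural to ask whether the vertex flow-cut gap
is bounded in every proper minor-closed class.

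Our theorem concerns fractional routing and loses a constant factor. It does not
address integral routing, and it leaves open the conjecture of~\cite{CFW} on the
exact obstructions to cut-sufficiency in planar networks.

\end{document}
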